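\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\Remarks{\medskip\noindent{\bf Remarks: }}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\Rad}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\hin}{h_{\mathrm{in}}}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}

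\begin{document}

\title[The Balescu--Lenard equation with Coulomb interactions]
{Coercivity estimates and global solutions for the Balescu--Lenard equation with Coulomb interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions of the spatially homogeneous Balescu--Lenard equation with Coulomb interactions, for which, to our knowledge, only linearized results were available. Small relative perturbations of a Maxwellian, with the same mass, momentum and energy, give unique global solutions which relax at a stretched exponential rate. The estimates are constructive and uniform in the Coulomb logarithm. The solutions differ from those of the Landau equation by at most a multiple of the inverse of this logarithm, for all time. When the Coulomb logarithm is large we also obtain global solutions far from equilibrium, in particular for a dense set of isotropic data. The main tool is a coercivity estimate for the linearized operator in spaces without Gaussian weight.
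\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

Our subject is the collisional relaxation of a plasma when the dynamical screening of the Coulomb force is taken into account. We prove coercivity estimates for the linearized collision operator and use them to solve the nonlinear equation globally in time. We begin with the equations.

\subsection{The models}
The velocity distribution $F(t,v)$, $v\in\R^3$, of a spatially homogeneous plasma obeys the {\em Balescu--Lenard equation} \cite{Ba,Le}
\begin{equation}\label{BL}
\pa_tF=\nabla\cdot\int_{\R^3}\mathbf B_F(v,v_*)\big[F_*\nabla F-F(\nabla F)_*\big]\,dv_*,
\end{equation}
where $F_*=F(v_*)$. The kernel depends on the unknown through the {\em dielectric function} $\epsilon_F$:
\begin{gather*}
\mathbf B_F(v,v_*)=\mu\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\,
\frac{\delta(k\cdot(v-v_*))}{|\epsilon_F(k,k\cdot v)|^2}\,dk,\\
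\epsilon_F(k,k\cdot v)=1+\frac1{|k|^2}\int_{\R^3}\frac{k\cdot\nabla F(v_*)}{k\cdot(v-v_*)-i0}\,dv_*.
\end{gather*}
Lengths are measured in Debye lengths. The truncation at $k_0$, the inverse distance of closest approach, is part of the model, and there is no truncation at small $k$. In a weakly coupled plasma $k_0$ is large, and we assume $k_0\ge e$. The unit of time is fixed by taking for $\mu$ the inverse of the {\em Coulomb logarithm}:
\[ \mu=1/\log k_0\in(0,1]. \]
By the case $\mu=0$ of \eqref{BL} we mean the {\em Landau equation}. Its kernel is $\pi|v-v_*|^{-1}\mathbf P(v-v_*)$, where $\mathbf P(y)$ projects orthogonally on $y^\perp$.

Both equations are conveniently written with the Radon transform and its adjoint,
\[ \Rad F(\om,u)=\int_{\om\cdot v=u}F,\qquad \Rad^*p(v)=\int_{\Sph}p(\om,\om\cdot v)\,d\om . \]
For functions of $(\om,u)\in\Sph\times\R$ a prime stands for $\pa_u$. When such functions appear next to functions of $v$, they are evaluated at $u=\om\cdot v$. We write $\pa_\om=\om\cdot\nabla_v$ and $\jp{\cdot}=(1+|\cdot|^2)^{1/2}$. Set
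\[ G=\Rad F,\qquad X(\om,u)=\mathrm{p.v.}\!\int_\R\frac{G'(\om,s)}{u-s}\,ds,\qquad Y=\pi G'. \]
For $k=|k|\om$ we have $\epsilon_F=1+|k|^{-2}(X+iY)$. In polar coordinates \eqref{BL} becomes
\begin{equation}\label{BLR}
\pa_tF=\nabla\cdot\int_{\Sph}\om\,J\,\big(G\,\pa_\om F-G'F\big)\,d\om,\qquad
J=\frac\mu2\int_0^{k_0^2}\frac{\tau\,d\tau}{(\tau+X)^2+Y^2},
\end{equation}
with $J=1$ when $\mu=0$. The factor $J$ is finite under the stability condition of Penrose \cite{Pe},
\begin{equation}\label{P}
X+iY\notin(-\infty,0]\quad\text{for all }(\om,u).
\end{equation}

The integral of $G\,\pa_\om F-G'F$ over the plane $\om\cdot v=u$ is zero, and $\pa_\om\psi$ is constant on this plane for $\psi=1,v_i,|v|^2$. Hence mass, momentum and energy are conserved, whatever the function $J(\om,u)$ is.

\subsection{Linearization}
Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $m(u)=\Rad M=(2\pi)^{-1/2}e^{-u^2/2}$. If $F=M(1+h)$, then $G=m(1+\bar h)$, where
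\[ \bar h(\om,u)=\frac1{2\pi}\int_{\om^\perp}h(u\om+\xi)\,e^{-|\xi|^2/2}\,d\xi . \]
With the notation
\[ a=JG,\qquad b=\frac{a\,\bar h'}{1+\bar h},\qquad \bA=\Rad^*[\om\otimes\om\,a],\qquad \bb=\Rad^*[\om\,b], \]
equation \eqref{BLR} is equivalent to
\begin{equation}\label{eqh}
\pa_th=(\nabla-v)\cdot\big(\bA\nabla h-(1+h)\,\bb\big).
\end{equation}
Let $X_0(u)$, $a_0(u)$ and $\bA_0(v)$ be the values of $X$, $a$ and $\bA$ at $h=0$. The {\em linearized operator} is $L_\mu=\cA+\cK$, with
\[ \cA h=(\nabla-v)\cdot(\bA_0\nabla h),\qquad \cK h=\Rad^*\big[ua_0\bar h'-(a_0\bar h')'\big]. \]
We put $|\xi|_A^2=\bA_0(v)\xi\cdot\xi$ and $|\xi|_{A^{-1}}^2=\bA_0(v)^{-1}\xi\cdot\xi$. The Dirichlet form of $L_\mu$ in $L^2(M)=L^2(M\,dv)$ is
\begin{equation}\label{Dir}
\cD_\mu(h)=\iint a_0\,(\pa_\om h-\bar h')^2M\,d\om\,dv
=\int|\nabla h|_A^2M\,dv-\iint a_0\,m\,(\bar h')^2\,d\om\,du .
\end{equation}
Finally, $\Pi$ denotes the orthogonal projection in $L^2(M)$ on the span of $1,v_1,v_2,v_3,|v|^2$.

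\subsection{Assumptions on the initial datum}
Let $\Omega_1,\Omega_2,\Omega_3$ be the components of $v\times\nabla$, and let $\Omega^\beta$ denote a product of $|\beta|$ of them. We work in the space $\cX$ with norm
\[ \|h\|_\cX^2=\sum_{|\alpha|\le2,\ |\beta|\le2}\int_{\R^3}|\pa^\alpha\Omega^\beta h|^2\,\jp v^{-3/2}\,dv . \]
Its elements are bounded and continuous. The initial datum $F(0)=M(1+\hin)$ will always satisfy
\begin{equation}\label{data}
\hin\in\cX,\qquad \Pi\hin=0 .
\end{equation}
A {\em strong solution} on $[0,T]$ is a function $h\in C([0,T];\cX)$ with $\Pi h=0$ and
\[ \sum_{|\alpha|\le2,\ |\beta|\le2}\int_0^T\!\!\int_{\R^3}|\nabla\pa^\alpha\Omega^\beta h|_A^2\,\jp v^{-3/2}\,dv\,dt<\infty, \]
such that $a$ and $b$ are locally bounded and \eqref{eqh} holds in the sense of distributions. It is global if it is a strong solution for every $T$.

\subsection{Motivation}
Mouhot \cite{Mo} gave constructive coercivity estimates for the linearized Boltzmann and Landau operators, as a basis for a quantitative theory of relaxation. For Coulomb interactions, after a dilation of the velocities, \cite[Theorem~1.3]{Mo} states that
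\begin{equation}\label{Mouhot}
\cD_0(h)\ge c\int_{\R^3}\big(\jp v^{-3}|\nabla h|^2+\jp v^{-1}h^2\big)M\,dv\qquad\text{if }\Pi h=0,
\end{equation}
with an explicit $c>0$; see also \cite{Guo,MS}. For the Landau equation such a theory is now available, both near equilibrium \cite{Guo,SG,CM} and, in the homogeneous case, for large data \cite{CDH,GS}.

The Landau equation, however, treats screening by a truncation at the Debye length put in by hand. It is regarded as the leading term of \eqref{BL} for large $\log k_0$ (see the discussion in \cite{AV}), and much less is known about \eqref{BL} itself. Two works are closest to ours.
\begin{itemize}
\item Strain \cite{St} studied the linearized equation with Coulomb interactions. He showed that the kernel $\mathbf B_M$ can exceed the Landau kernel by an exponentially large factor. He also found the logarithmic correction in $\bA_0$, and proved coercivity in $L^2(M)$ and decay for the linear flow.
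\item Duerinckx and Winter \cite{DW} treated the nonlinear equation for smooth, integrable interaction potentials. They obtained global solutions near equilibrium, local solutions away from it, and a Landau approximation. For such potentials $|\epsilon_M|$ is bounded from below, so that screening can be handled perturbatively. The Coulomb case is left open there.
\end{itemize}
In the Coulomb case $|\epsilon_M|$ is exponentially small near $|k|=1/|u|$ for large $|u|$, because long plasma waves are very weakly damped. We know of no earlier existence theorem for the nonlinear equation \eqref{BL}, even for short times.

\subsection{Statements of the results}
Throughout the paper
\[ \ell(r)=1+\mu\log\jp r . \]

\begin{theorem}[Global solutions near equilibrium]\label{T1}
There are constants $c_*,c,C>0$, independent of $\mu\in[0,1]$, with the following property. If \eqref{data} holds and $\|\hin\|_\cX\le c_*$, then \eqref{BL} has a unique global strong solution $F=M(1+h)$. For every $t\ge0$ it satisfies \eqref{P} and
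\begin{gather}
|F(t,v)-M(v)|\le C\,\|\hin\|_\cX\,M(v),\label{unif}\\
\|h(t)\|_{L^2(M)}\le C\,\|\hin\|_\cX\,\exp\big(-c\,(t\,\ell(t))^{2/3}\big).\label{decay}
\end{gather}
\end{theorem}

\Remarks

1. The proof is constructive. Its only input from kinetic theory is \eqref{Mouhot}. For $\mu=0$, \eqref{decay} has the exponent $t^{2/3}$ known for the Landau equation \cite{SG}. For $\mu>0$ the bound gains a logarithm.

\smallskip
2. No such theorem can hold in the spaces normally used near equilibrium, in which $F-M$ is small in a Sobolev space with weight $M^{-1}$, or more generally $M^{-q}$ with $q<2$. Indeed, for isotropic $F$ one has
\begin{equation}\label{iso}
G'(u)=-2\pi u\,F(|u|).
\end{equation}
Cut $M$ off smoothly so that it vanishes on the shell $R\le|v|\le R+1$, and restore mass and energy by a small correction in the unit ball. As $R\to\infty$, the resulting $F$ tends to $M$ in all these spaces, and $X-X_0$ is exponentially small. Since $X_0\sim-u^{-2}$, we get $Y=0$ and $-1<X<0$ for $R\le|u|\le R+1$. Thus $J=+\infty$ there, and the diffusion matrix $\bA$ is infinite for all $|v|>R$. This is why we control the ratio $F/M$ uniformly.

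\smallskip
3. For the same reason, $\Pi\hin=0$ is a true assumption and not a normalization, since changing the Maxwellian takes $\hin$ out of $\cX$. It says that the tail of the datum is that of the Maxwellian with the same conserved quantities. We do not know whether it can be removed.

\begin{theorem}[The Landau approximation]\label{T2}
Under the assumptions of Theorem~\ref{T1}, let $h^\mu$ be the solution with parameter $\mu$. Then
\[ \sup_{t\ge0}\|h^\mu(t)-h^0(t)\|_{L^2(M)}\le\frac{C\,\|\hin\|_\cX}{\log k_0}. \]
\end{theorem}

When the Coulomb logarithm is large, the datum need not be close to equilibrium.

\begin{theorem}[Large data]\label{T3}
Assume that $\Pi\hin=0$, that $\inf(1+\hin)>0$, and that $\pa^\alpha\Omega^\beta\hin\in L^2(\jp v^{-3/2}dv)$ for all $\alpha,\beta$. Assume that $\hin$ is isotropic or, more generally, that the solution $M(1+h^0)$ of the Landau equation with this datum satisfies \eqref{P} for all $t\ge0$.

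Then there are $\mu_0,c,C>0$, depending on $\hin$, such that for $0<\mu\le\mu_0$ equation \eqref{BL} has a unique global strong solution $F=M(1+h^\mu)$. For all $t\ge0$ one has $C^{-1}M\le F\le CM$ and
\[ \|h^\mu(t)\|_{L^2(M)}\le Ce^{-c\,(t\ell(t))^{2/3}},\qquad \|h^\mu(t)-h^0(t)\|_{L^2(M)}\le\frac C{\log k_0}. \]
\end{theorem}

\Remarks

1. The theorem covers every smooth positive isotropic density which has the mass and energy of $M$ and equals $M$ outside a ball. These are dense in $L^1$ among the isotropic densities with this mass and energy.

\smallskip
2. Here we also use the large data theory of the Landau equation \cite{GS,CDH}, and we do not track the constants.

\subsection{Method of proof}
For $\mu>0$ the factor $J$ grows roughly like $e^{u^2/2}$, and the coefficient $a=JG$ decays only like $|u|^{-3}$. To leading order $a$ depends on the tail of $G$ only through $G'/G$. It is therefore an analytic function of $h$ in norms without Gaussian weight, and we need coercivity in such norms.

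The operator $\cA$ carries $h$ towards large velocities at a speed of order $\ell(|v|)|v|^{-2}$; this is the formation of the Maxwellian tail observed in \cite{MRC}. With a decreasing polynomial weight it gives a damping rate $\ell\jp v^{-3}$. The nonlocal part $\cK$ appears at first to be of size $\jp v^{-2}$, which is too large. Plancherel's formula for the three-dimensional Radon transform reduces this to $\jp v^{-3}$, and the logarithm in $\ell$ then makes the damping dominant. Bounded velocities are handled by \eqref{Mouhot}. Passing from $L^2(M)$ to another space through such a splitting is in the spirit of \cite{GMM,MM,CM}.

A single polynomial weight is not enough for our estimates, because $\cK h$ decays only like $|v|^{-1}$. We combine two powers, which cross at a radius $\rho(t)$ of order $t^{1/3}$. In the resulting norm the nonlinear terms are bounded by the dissipation, and a contraction argument applies for all time.

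\subsection{Plan of the paper}
Section~\ref{S2} contains the estimates on the linearized operator. Theorem~\ref{T1} is proved in Section~\ref{S3}, and Theorems~\ref{T2} and~\ref{T3} in Section~\ref{S4}.

\section{The linearized Balescu--Lenard operator}\label{S2}

The constants $c$, $C$, and those implied by $\lesssim$ and $\approx$, never depend on $\mu$. We write $r=|v|$ and $\eta(u)=\mu+\jp u^{-1}$. Note that
\begin{equation}\label{etal}
\frac{\eta(r)}{\ell(r)}\le\frac1{\log\jp r}+\frac1{\jp r},
\end{equation}
which tends to zero at infinity uniformly in $\mu$.

\subsection{The coefficients}
Introduce the variables
\begin{equation}\label{z}
z=z[h]=\big(\bar h,\ \bar h',\ \jp u^3(X-X_0)\big),
\end{equation}
which are linear in $h$. In terms of them
\[ G=m(1+z_1),\qquad X=X_0+\jp u^{-3}z_3,\qquad Y=\pi m\,\big(z_2-u(1+z_1)\big). \]
Call a smooth function $\Theta(\om,u,z)$ {\em admissible} if it is holomorphic in $z$ on a polydisc $\max|z_i|<z_*$ and bounded there, together with each of its derivatives in $(\om,u)$. If $\Theta$ depends on $\mu$ or $t$, the radius and the bounds are required to be uniform.

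\begin{lemma}\label{Lcoef}
For $0<\mu\le1$ write $J=1+\mu J^\sharp$. For small real $z$,
\[ GJ^\sharp=a^\sharp(u)+\jp u^{-4}\,\Theta^\sharp(u,z), \]
where $\Theta^\sharp$ is admissible and $\Theta^\sharp(u,0)=0$. Moreover $|\pa_u^ja^\sharp|\le C_j\jp u^{-3-j}$, and $2|u|^3a^\sharp(u)\to1$ as $|u|\to\infty$, uniformly in $\mu$.
\end{lemma}

\begin{proof}
With $\varkappa=k_0^2$ we have
\begin{equation}\label{Jsharp}
J^\sharp=\frac12\int_0^\varkappa\Big(\frac\tau{(\tau+X)^2+Y^2}-\frac{\mathbf 1_{\tau\ge1}}\tau\Big)d\tau .
\end{equation}
The Hilbert transform of the Gaussian gives $X_0(u)=1-ue^{-u^2/2}\int_0^ue^{s^2/2}ds$. Hence $X_0(0)=1$, and at infinity $X_0=-u^{-2}+O(u^{-4})$ and $X_0^{(j)}=O(|u|^{-2-j})$.

Let first $|u|\ge u_0$, with $u_0$ large, and $|z_i|\le1/2$. For real $z$ we have $-1/2<X<0$ and $Y\neq0$. With $T(y)=y^{-1}\arctan y$, integration gives
\[ J^\sharp=-\frac{\pi X}{2|Y|}+\frac14\log\frac{(1+X/\varkappa)^2+(Y/\varkappa)^2}{X^2+Y^2}
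+\frac{X}{2(\varkappa+X)}\,T\Big(\frac Y{\varkappa+X}\Big)-\frac12\,T\Big(\frac YX\Big). \]
For complex $z$, $X=-u^{-2}(1+O(|u|^{-1}))$ and $Y/X$ is exponentially small. So the last three terms extend holomorphically, and they and their derivatives grow at most polynomially in $u$. After multiplication by $G$ they decrease rapidly. With $\zeta=\mathrm{sgn}(u)\,z_2/(1+z_1)$, the first term multiplied by $G$ equals
\[ \frac{-X}{2(|u|-\zeta)}=-\frac{X_0}{2|u|}-\frac{X_0\,\zeta}{2|u|(|u|-\zeta)}-\frac{\jp u^{-3}z_3}{2(|u|-\zeta)}, \]
which has the required form.

Let now $|u|\le u_0+1$. At $z=0$, $Y$ vanishes only for $u=0$, where $X=1$. Therefore $|(\tau+X)^2+Y^2|\ge c(1+\tau)^2$ for $\tau\ge0$, first at $z=0$ and then for small complex $z$. The integrand in \eqref{Jsharp} and its derivatives in $u$ are then $O((1+\tau)^{-2})$. The two extensions agree where both are defined, since they agree for real $z$.
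\end{proof}

At $h=0$ we have $|X+iY|\le C$, and so $J\ge\frac\mu2\int_1^{\varkappa}\tau(\tau+C)^{-2}d\tau\ge(1+C)^{-2}$. Since $a_0=m+\mu a^\sharp$, the lemma gives
\begin{gather}
a_0\approx m+\mu\jp u^{-3},\qquad |a_0^{(j)}|\le C_j\,\eta\,\jp u^{-3-j},\label{a0}\\
a-a_0=mz_1+\mu\jp u^{-4}\Theta^\sharp(u,z),\qquad |a-a_0|\lesssim|z|\,a_0 .\label{amina0}
\end{gather}
For a function of $u$ alone, $\Rad^*p(v)=\frac{2\pi}r\int_{-r}^rp\,du$. The eigenvalues of $\bA_0$ on $\R v$ and on $v^\perp$ are thus
\begin{equation}\label{eig}
\lambda_\parallel=\frac{2\pi}{r^3}\int_{-r}^ru^2a_0\,du\approx\frac{\ell(r)}{\jp r^{3}},\qquad
\lambda_\perp=\frac\pi r\int_{-r}^r\Big(1-\frac{u^2}{r^2}\Big)a_0\,du\approx\frac1{\jp r}.
\end{equation}
In particular $\ell\jp v^{-3}|\xi|^2\lesssim|\xi|_A^2\lesssim|\xi|^2$. The upper bounds in \eqref{eig} still hold with $\eta\jp u^{-3}$ in place of $a_0$. By the Cauchy--Schwarz inequality in $\om$ it follows that
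\begin{equation}\label{forms}
\begin{aligned}
|p|\lesssim\eta\jp u^{-3}\ &\Longrightarrow\ |\Rad^*[\om\otimes\om\,p]\,\xi|_{A^{-1}}\lesssim|\xi|_A,\\
|p|\lesssim\eta\jp u^{-2}\ &\Longrightarrow\ |\Rad^*[\om\,p]|_{A^{-1}}\lesssim1 .
\end{aligned}
\end{equation}

\subsection{Coercivity with Gaussian weight}
For fixed $k_0$, the asymptotics \eqref{eig} and the next estimate go back to \cite{St}. We need uniformity in $k_0$, which follows quickly from \eqref{Mouhot}.

\begin{lemma}\label{LGauss}
If $\Pi h=0$ and the right-hand side below is finite, then
\[ \cD_\mu(h)\ge c\int_{\R^3}\big(|\nabla h|_A^2+\ell\,\jp v^{-1}h^2\big)M\,dv . \]
\end{lemma}

\begin{proof}
Since $a_0\gtrsim m$, we have $\cD_\mu\gtrsim\cD_0$. The Cauchy--Schwarz inequality gives
\[ (\bar h')^2\lesssim\int_{\om^\perp}|\nabla h(u\om+\xi)|^2\jp\xi^{-3}e^{-|\xi|^2/2}d\xi . \]
As $a_0\lesssim\jp u^{-3}$ and $\jp u\jp\xi\ge\jp{u\om+\xi}$, the last term in \eqref{Dir} is at most $C\int\jp v^{-3}|\nabla h|^2M$. By \eqref{Mouhot}, $\int|\nabla h|_A^2M\lesssim\cD_\mu(h)$. Next, $\nabla\cdot(\bA_0v)=4\pi a_0(r)$ and $\nabla M=-vM$, so
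\[ \int|v|_A^2\,h^2M\,dv=\int\big(2h\,\bA_0v\cdot\nabla h+4\pi a_0(r)h^2\big)M\,dv . \]
Hence $\int|v|_A^2h^2M\lesssim\int(|\nabla h|_A^2+\jp v^{-3}h^2)M$. We conclude with \eqref{Mouhot}, because $|v|_A^2\approx\ell\jp v^{-1}$ for $r\ge1$.
\end{proof}

\subsection{Norms without Gaussian weight}
We first set up a notation which takes care of the angular derivatives. Let $\fA=H^2(SO(3))$, with the Hilbert norm $\nn\cdot$ defined by the right-invariant vector fields corresponding to $\Omega_1,\Omega_2,\Omega_3$. Since $SO(3)$ has dimension three,
\[ \sup|\phi|\lesssim\nn\phi,\qquad\nn{\phi\psi}\lesssim\nn\phi\,\nn\psi . \]
We replace a function $h(v)$ by $h(Ov)$, a vector field $T(v)$ by $O^{-1}T(Ov)$ (and likewise for tensors), and $p(\om,u)$ by $p(O\om,u)$. Letting $O$ vary in $SO(3)$, we regard the components of these objects as $\fA$-valued. This operation commutes with $\nabla$, $\Rad$, $\Rad^*$ and $h\mapsto\bar h$, and it leaves $\bA_0$ unchanged. The norms $\nn\cdot$, $\nn\cdot_A$ and $\nn\cdot_{A^{-1}}$ of tensors are defined with the scalar product $(\cdot,\cdot)$ of $\fA$; in the last two, $\bA_0^{\pm1}$ acts only on the index of the gradient or of the flux.

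By right invariance, $\nn{T(v)}$ {\em depends only on $r$, and $\nn{p(\om,u)}$ only on $u$}. Moreover $\|h\|_\cX^2\approx\sum_{j\le2}\int\nn{\nabla^jh}^2\jp v^{-3/2}dv$.

Let $\rho\ge1$ be a parameter. {\em Constants do not depend on $\rho$}, except where we work on a bounded time interval and say so. Define
\[ \varpi(r)=\Big(\frac\rho{\jp r}\Big)^4+\Big(\frac{\jp r}\rho\Big)^{1/2}\ge1,\qquad
w=\jp r^{-2}\varpi,\qquad d=\jp r^{-3}+\rho^{-3}. \]
The energy and the dissipation of $h$ are $E=E_0+E_1+E_2$ and $D=D_0+D_1+D_2$, where
\begin{gather*}
E_j=\int\nn{\nabla^jh}^2w\,dv,\\
D_j=\int\Big(\nn{\nabla\nabla^jh}_A^2+\big(\ell\jp v^{-3}+\rho^{-3}\big)\nn{\nabla^jh}^2\Big)w\,dv .
\end{gather*}
A {\em source} is a distribution $S=S_0+\nabla\cdot S_1$, given with its decomposition. We measure it by
\[ |S|_*^2=\|S_0\|_*^2+\sum_{j\le2}\int\nn{\nabla^jS_1}_{A^{-1}}^2w\,dv,\qquad
\|S_0\|_*^2=\sum_{j\le2}\int\nn{\nabla^jS_0}^2\,\frac wd\,dv . \]
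Since $\nabla w$ is radial and $|\nabla w|\lesssim w$, an integration by parts gives
\begin{equation}\label{dual}
\Big|\int(\nabla^jS,\nabla^jh)\,w\,dv\Big|\lesssim|S|_*\,D_j^{1/2},\qquad j\le2 .
\end{equation}
For $W=w$ or $W=w/d$, the Sobolev inequality in the variable $r$ gives
\begin{equation}\label{sob}
\sup_{r\ge1}\,r^2W\nn T^2\lesssim\int\big(\nn T^2+\nn{\nabla T}^2\big)W\,dv .
\end{equation}
Together with the embedding $H^2\subset L^\infty$ on the unit ball, this yields
\begin{equation}\label{sup}
\sup_{\R^3}\,\nn h+\sup_{r\ge1}\,\nn{\nabla h}\lesssim E^{1/2}.
\end{equation}
For functions of $(\om,u)$ we use the two norms
\[ \|p\|_{(k)}^2=\sum_{i\le k}\int_\R\nn{p^{(i)}}^2du,\qquad
|p|_k^2=\sum_{i\le k}\int_\R\nn{p^{(i)}}^2\jp u^{-3}\varpi(u)\,du . \]

\begin{lemma}\label{Lbar}
For $j\le2$,
\[ \int_\R\nn{\bar h^{(j)}}^2\varpi\,du\lesssim E_j,\qquad
\int_\R\big(\nn{\bar h^{(j)}}^2+\nn{\bar h^{(j+1)}}^2\big)\,\ell\,\jp u^{-3}\varpi\,du\lesssim D_j . \]
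\end{lemma}

\begin{proof}
The function $\bar h^{(i)}$ is the Gaussian mean of $\pa_\om^ih$ on a plane. By Jensen's inequality, $\nn{\bar h^{(i)}}^2$ is bounded by the Gaussian mean of $\nn{\nabla^ih}^2$, which equals
\begin{equation}\label{mean}
\int_{|u|}^\infty\nn{\nabla^ih}^2(r)\,e^{-(r^2-u^2)/2}\,r\,dr .
\end{equation}
The weights $W=\varpi$ and $W=\ell\jp\cdot^{-3}\varpi$ are even and satisfy $W(u)\lesssim\jp{r-u}^8W(r)$. Hence
\[ r\int_{-r}^rW(u)e^{-(r^2-u^2)/2}du\lesssim r\,W(r)\int_0^r\jp x^8e^{-rx/2}dx\lesssim\frac{r^2}{\jp r^2}W(r). \]
By Fubini's theorem, $\int\nn{\bar h^{(i)}}^2W\,du\lesssim\int\nn{\nabla^ih}^2\jp v^{-2}W\,dv$. Both claims follow, using \eqref{eig} when $i=j+1$.
\end{proof}

All the nonlocal terms will be written in the form
\[ \sT(p,q)=\Rad^*\big[(\jp u^{-2}p)'+\jp u^{-3}q\big]. \]

\begin{lemma}\label{LT}
For $j\le2$,
\[ \int\nn{\nabla^j\sT(p,q)}^2\,\frac wd\,dv\lesssim|p|_j^2+|q|_{\max(j-1,0)}^2 . \]
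In particular $\|\sT(p,q)\|_*\lesssim|p|_2+|q|_1$.
\end{lemma}

\begin{proof}
The Fourier transform of $\Rad g(\om,\cdot)$ is $\tau\mapsto\hat g(\tau\om)$. This gives the classical identity
\begin{equation}\label{Planch}
\|\pa_u\Rad g\|_{L^2(\Sph\times\R)}^2=8\pi^2\|g\|_{L^2(\R^3)}^2 .
\end{equation}
If $g$ is supported in $\{r\le R\}$, then $\Rad g$ is supported in $\{|u|\le R\}$. By duality,
\[ \int_{r\le R}\nn{\Rad^*[P']}^2dv\le8\pi^2\iint_{|u|\le R}\nn P^2\,d\om\,du . \]
Integrating in $R$, we may replace the indicator functions by any nonincreasing weight. Now
\begin{equation}\label{wd}
\frac wd\approx\rho^4\jp r^{-3}\ \text{ if }\jp r\le\rho,\qquad
\frac wd\approx\rho^{5/2}\jp r^{-3/2}\ \text{ if }\jp r\ge\rho,
\end{equation}
so $w/d$ is comparable to such a weight. Take $P=\jp u^{-2}p+\int_0^u\jp s^{-3}q\,ds$. Then $\nabla^j\sT(p,q)=\Rad^*[(\om^{\otimes j}P^{(j)})']$, and it remains to bound $\int\nn{P^{(j)}}^2(w/d)\,du$.

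Since $\jp u^{-4}w/d\le\jp u^{-3}\varpi$, this is immediate except for the integral term when $j=0$. For that term we need, on each half-line,
\[ \int_0^\infty\Big(\int_0^u\jp s^{-3}f\,ds\Big)^2\frac wd\,du\lesssim\int_0^\infty f^2\jp u^{-3}\varpi\,du . \]
By the weighted Hardy inequality \cite{Mu}, the best constant here is at most
\[ 4\,\sup_{r>0}\Big(\int_r^\infty\frac wd\,du\Big)\Big(\int_0^r\jp u^{-3}\varpi^{-1}du\Big). \]
If $\jp r\le\rho$, the two factors are $O(\rho^4\jp r^{-2})$ and $O(\rho^{-4}\jp r^2)$. If $\jp r\ge\rho$, they are $O(\rho^2)$ and $O(\rho^{-2})$.
\end{proof}

For instance,
\begin{equation}\label{KT}
\cK h=\sT(p_L,q_L),\qquad p_L=\jp u^2a_0\,(u\bar h-\bar h'),\quad q_L=-\jp u^3(ua_0)'\,\bar h,
\end{equation}
so that $\|\cK h\|_*\lesssim D^{1/2}$ by \eqref{a0} and Lemmas~\ref{Lbar} and~\ref{LT}.

\subsection{Bounded time intervals}
From now on
\[ \rho=\rho(t)=(\rho_0^3+\lambda t)^{1/3}, \]
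where $\lambda>0$ and $\rho_0\ge1$ are chosen in Proposition~\ref{Plin}. For an interval $I=[t_0,t_1]$ or $[t_0,\infty)$ with $t_0\ge0$, let $\cY(I)\subset C(I;\cX)$ and $\cZ(I)$ be the Banach spaces with norms
\[ \|h\|_{\cY}^2=\sup_IE+\int_ID\,dt,\qquad\|S\|_{\cZ}^2=\int_I|S|_*^2\,dt . \]
On a bounded interval $w\approx\jp v^{-3/2}$ and $d\approx1$, and the linear theory is of a standard kind.

\begin{lemma}\label{Lloc}
Let $I$ be bounded. Let $a_1(t,\om,u)$ and $b_1(t,\om,u)$ be smooth in $(\om,u)$ and rapidly decreasing in $u$ with all their derivatives, uniformly on $I$. Put $\bA=\Rad^*[\om\otimes\om\,(a_0+a_1)]$ and $\bb=\Rad^*[\om\,b_1]$, and assume that $\bA\ge c\bA_0$. Let $\cB(t)=\cB_0+\nabla\cdot\cB_1$ be linear, with
\[ \|\cB_0g\|_*\lesssim D(g)^{1/2},\qquad|\nabla\cdot\cB_1g|_*\lesssim E(g)^{1/2}. \]
Then, given $g(t_0)\in\cX$ and $S\in\cZ(I)$, the equation
\[ \pa_tg=(\nabla-v)\cdot(\bA\nabla g-g\,\bb)+\cB g+S \]
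has a unique solution in $\cY(I)$, and $\|g\|_\cY\le C_I(\|g(t_0)\|_\cX+\|S\|_\cZ)$. The constant depends only on $I$ and on the bounds assumed. If $\cB=0$ and each derivative $\pa^\alpha\Omega^\beta$ of $g(t_0)$ and of $S$ is bounded in $L^2(\jp v^{-3/2}dv)$, the same is true of $g$.
\end{lemma}

\begin{proof}
Constants may depend on $I$. Apply $Z=\pa^\alpha\Omega^\beta$ to the equation and test with $\jp v^{-3/2}Zg$. When $\Omega_i$ or $\pa_i$ falls on $\bA$ or on the drift $\bA v+\bb$, it produces a coefficient of the same form, in which the function under $\Rad^*$ is differentiated in $\om$ or in $u$. So \eqref{forms} applies to all these coefficients. The coefficient $v\cdot\bb-\nabla\cdot\bb$ is bounded with all its derivatives.

The principal term gives $-c\int|\nabla Zg|_A^2\jp v^{-3/2}$. Its commutators are bounded by integrals of $|\nabla Z'g|_A(|\nabla Zg|_A+|Zg|)$, with $Z'$ of lower order than $Z$. All the other terms are $O((DE)^{1/2}+|S|_*D^{1/2})$. Summing over $Z$ with coefficients which decrease quickly with the order, we obtain $\tilde E\approx E$ such that
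\[ \frac{d\tilde E}{dt}+cD\le C\big(\tilde E+|S|_*^2\big). \]
The computation is valid for any solution in $\cY(I)$. Indeed $g\in L^2_tH^3_{\rm loc}(\fA)$ and $\pa_tg\in L^2_tH^1_{\rm loc}(\fA)$, so one may insert a cutoff $\chi(v/n)^2$ and let $n\to\infty$. This proves the estimate and uniqueness.

For existence, add $\varepsilon\Delta g$. The equation becomes uniformly parabolic, with smooth bounded coefficients and a lower order perturbation $\cB$, and it is solvable in polynomially weighted Sobolev spaces. The estimate is uniform in $\varepsilon\le1$, and we pass to a weak limit. Continuity in $\cX$ follows from the energy identity. When $\cB=0$, the argument applies to any number of derivatives.
\end{proof}

\subsection{Coercivity without Gaussian weight}
We now prove the main linear estimate. The condition $\Pi S=0$ means that $\int S\psi M\,dv=0$ for $\psi=1,v_i,|v|^2$.

\begin{proposition}\label{Plin}
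One can choose $\lambda$, $\rho_0$ and $C$, independent of $\mu$, such that the following holds on every interval $I$, bounded or not. If $h(t_0)\in\cX$, $S\in\cZ(I)$, $\Pi h(t_0)=0$ and $\Pi S=0$, then the solution of $\pa_th=L_\mu h+S$ satisfies $\Pi h=0$ and
\[ \|h\|_{\cY(I)}\le C\big(E(t_0)^{1/2}+\|S\|_{\cZ(I)}\big). \]
\end{proposition}

\begin{proof}
Lemma~\ref{Lloc}, with $a_1=b_1=0$ and $\cB=\cK$, provides the solution and justifies the computations below. The conservation laws give $\Pi h=0$. Until the last step, constants do not depend on $\rho_0$. Put
\[ U_j=\rho^4\int\nn{\nabla^jh}^2M\,dv,\qquad V=\rho^4\int\nn h^2\jp v^{-1}M\,dv . \]
Since $w\ge\rho^4\jp v^{-6}$, we have
\begin{equation}\label{U}
U_0\lesssim\min\big(E_0,\,D_0,\,(VD_0)^{1/2}\big),\qquad U_j\lesssim D_{j-1}\quad(j=1,2).
\end{equation}

\smallskip\noindent{\bf Step 1}. We start with $\cA$. For $\kappa\in\{3/2,6\}$ and an $\fA$-valued $g$, integration by parts gives
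\[ \int(\cA g,g)\jp v^{-\kappa}dv=-\int\nn{\nabla g}_A^2\jp v^{-\kappa}dv+\frac12\int\nn g^2\,r^{-2}\pa_r(\Lambda\varphi)\,dv, \]
where $\Lambda=r^3\lambda_\parallel$ and $\varphi=\jp r^{-\kappa}(1-\kappa\jp r^{-2})$. For $r\ge1$ we have $\Lambda\approx\ell$ and $\pa_r\Lambda=4\pi r^2a_0(r)\lesssim\eta/r$. Thus $r^{-2}\pa_r(\Lambda\varphi)$ is locally bounded, and for large $r$
\[ r^{-2}\pa_r(\Lambda\varphi)\le\jp r^{-3-\kappa}(C\eta-c\ell). \]
We use \eqref{etal} and $w=\rho^4\jp v^{-6}+\rho^{-1/2}\jp v^{-3/2}$. For some $c_1>0$ we obtain
\[ \int(\cA g,g)\,w\le-\int\big(\nn{\nabla g}_A^2+c_1\ell\jp v^{-3}\nn g^2\big)w+C\rho^4\int\nn g^2M . \]
Next, $\rho^4\jp v^{-6}\le\min(1,(\rho/\jp v)^{9/2})\,w\le\rho^3\jp v^{-3}w$, so that
\[ \pa_tw=\frac\lambda{3\rho^3}\Big(\frac92\rho^4\jp v^{-6}-\frac w2\Big)\le\lambda\Big(\frac32\jp v^{-3}-\frac16\rho^{-3}\Big)w . \]
We choose $\lambda=c_1$. Taking for $g$ the components of $\nabla^jh$, we get
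\begin{equation}\label{st1}
\int(\cA\nabla^jh,\nabla^jh)\,w+\frac12\int\nn{\nabla^jh}^2\pa_tw\le-cD_j+CU_j .
\end{equation}

\smallskip\noindent{\bf Step 2}. For $|\alpha|=j\in\{1,2\}$, the commutator $[\pa^\alpha,\cA]h$ is a linear combination of the terms
\[ \nabla\cdot\big(\pa^\gamma\bA_0\,\nabla\pa^{\alpha-\gamma}h\big)-\pa^\gamma(\bA_0v)\cdot\nabla\pa^{\alpha-\gamma}h,\qquad0<\gamma\le\alpha . \]
By \eqref{a0} and \eqref{forms}, $|\pa^\gamma\bA_0\,\xi|_{A^{-1}}\lesssim|\xi|_A$. From $\bA_0v=r^{-3}\Lambda v$ we get $|\pa^\gamma(\bA_0v)|\lesssim\ell\jp v^{-3}$ for $r\ge1$. For $r\le1$ the same bound follows from $\bA_0v=\Rad^*[\om\,ua_0]$. Since $\ell\jp v^{-3}|\xi|^2\lesssim|\xi|_A^2$,
\begin{equation}\label{st2}
\Big|\int([\nabla^j,\cA]h,\nabla^jh)\,w\Big|\lesssim D_j^{1/2}\Big(\sum_{i<j}D_i\Big)^{1/2}.
\end{equation}

\smallskip\noindent{\bf Step 3}. We turn to $\cK$. By \eqref{KT}, \eqref{a0} and Lemma~\ref{LT},
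\[ \int\nn{\nabla^j\cK h}^2\,\frac wd\,dv\lesssim\sum_{i\le j+1}\int_\R\nn{\bar h^{(i)}}^2\,\eta^2\jp u^{-3}\varpi\,du . \]
Let $R\ge2$. For $|u|\ge R$ we have $\eta^2\lesssim\ell/\log R$ by \eqref{etal}. By Lemma~\ref{Lbar}, this region contributes at most $C(\log R)^{-1}\sum_{i\le j}D_i$.

For $|u|\le R$ we use $\jp u^{-3}\varpi\le2\rho^4$ and $m\bar h=\Rad(Mh)$. By \eqref{Planch}, for $i\ge1$ the $L^2$ norm of $(m\bar h)^{(i)}$ is controlled by that of $\nabla^{i-1}(Mh)$. For $i=0$ we use Jensen's inequality. So this region contributes at most $C_R\sum_{i\le j}U_i$. Therefore
\begin{equation}\label{st3}
\Big|\int(\nabla^j\cK h,\nabla^jh)\,w\Big|\le CD_j^{1/2}\Big(\frac1{\log R}\sum_{i\le j}D_i+C_R\sum_{i\le j}U_i\Big)^{1/2}.
\end{equation}
We fix $R$ large. Then \eqref{dual} and \eqref{U}--\eqref{st3} give
\[ \frac{dE_j}{dt}+cD_j\le C\Big(\sum_{i<j}D_i+U_0+|S|_*^2\Big),\qquad j=0,1,2 . \]
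Let $\tilde E=E_0+\vartheta E_1+\vartheta^2E_2$ with $\vartheta$ small. Using $U_0\lesssim(VD_0)^{1/2}$ we obtain
\begin{equation}\label{st3b}
\frac{d\tilde E}{dt}+cD\le C\big(V+|S|_*^2\big).
\end{equation}

\smallskip\noindent{\bf Step 4}. The operators $L_\mu$ and $\Pi$ commute with rotations, so Lemma~\ref{LGauss} applies to each $\Omega^\beta h$. Moreover $\rho^4|\int(S,h)M|\lesssim|S|_*D^{1/2}$. Differentiating the factor $\rho^4$ in $U_0$ produces $\frac43\lambda\rho^{-3}U_0\lesssim\rho_0^{-3}D$. Hence
\[ \frac{dU_0}{dt}+cV\le C\rho_0^{-3}D+C|S|_*D^{1/2}. \]
We add $K$ times this inequality to \eqref{st3b}, with $K$ large enough to absorb $V$. We then take $\rho_0$ large enough to absorb $CK\rho_0^{-3}D$. The result is
\[ \frac d{dt}(\tilde E+KU_0)+cD\le C|S|_*^2 . \]
Since $\tilde E+KU_0\approx E$, the proposition follows by integration.
\end{proof}

\section{The Balescu--Lenard equation near equilibrium}\label{S3}

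\subsection{The nonlinear terms}
In this subsection $h$ may be complex-valued. We first estimate nonlinear functions of the variables \eqref{z}.

\begin{lemma}\label{Lcomp}
Let $\Theta$ be admissible and vanish at $z=0$. Assume that $\Pi h=0$ and that $E$ is small enough. Then $\theta=\Theta(\om,u,z[h])$ satisfies
\[ |\theta|_1+\rho\int_\R\jp u^{-2}\nn\theta\,du\lesssim E^{1/2},\qquad|\theta|_2\lesssim D^{1/2}. \]
If $\Theta=O(|z|^2)$, then $|\theta|_2\lesssim(ED)^{1/2}$.
\end{lemma}

\begin{proof}
Let $f=(m\bar h)'$. Since $Mh$ has zero mass and momentum, $\int s^nf\,ds=0$ for $n=0,1,2$. Therefore
\[ X-X_0=\mathrm{p.v.}\!\int\frac{f(s)}{u-s}\,ds,\qquad u^3(X-X_0)=\mathrm{p.v.}\!\int\frac{s^3f(s)}{u-s}\,ds . \]
The Hilbert transform is bounded on $H^k(\R;\fA)$, and $\rho^4\jp u^{-7}\le\jp u^{-3}\varpi\le2\rho^4$. Hence, for $k\le2$,
\[ \|z_3\|_{(k)}\lesssim\rho^{-2}|\bar h|_{k+1},\qquad|z_3|_k\lesssim|\bar h|_{k+1}. \]
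With Lemma~\ref{Lbar} this gives
\begin{equation}\label{zest}
\sup_u\,\nn z+\|z\|_{(1)}+|z|_1\lesssim E^{1/2},\qquad|z|_2\lesssim D^{1/2}.
\end{equation}
Since $\int\jp u^{-4}\varpi^{-1}du\lesssim\rho^{-3}$, the same bounds and the Cauchy--Schwarz inequality give
\begin{equation}\label{zL1}
\int\jp u^{-2}\nn z\,du\lesssim(\rho^{-3/2}+\rho^{-2})\,E^{1/2}.
\end{equation}

The one-dimensional Sobolev inequality, with and without weight, yields
\begin{gather*}
\|pq\|_{(1)}\lesssim\|p\|_{(1)}\|q\|_{(1)},\qquad|pq|_1\lesssim\|p\|_{(1)}|q|_1,\\
|pq|_2\lesssim\|p\|_{(1)}|q|_2+|p|_2\|q\|_{(1)} .
\end{gather*}
By induction, a monomial $z^n$ of degree $|n|\ge1$ satisfies
\[ \nn{z^n}\le(CE^{1/2})^{|n|-1}\nn z,\qquad|z^n|_k\le(CE^{1/2})^{|n|-1}|z|_k\quad(k=1,2). \]
Expand $\Theta=\sum\Theta_n(\om,u)z^n$. By Cauchy's estimates, each derivative of $\Theta_n$ is $O(z_*^{-|n|})$. The series therefore converges when $E$ is small, and the claims follow from \eqref{zest} and \eqref{zL1}.
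\end{proof}

Given $\theta_1(\om,u)$, $\theta_2(\om,u)$ and $\sigma(v)$, define the source
\begin{gather*}
\sN(\theta_1,\theta_2,\sigma)h=(\sigma h-\bc\cdot\nabla h)+\nabla\cdot(\tilde\bA\nabla h),\\
\tilde\bA=\Rad^*[\om\otimes\om\,\jp u^{-4}\theta_1],\qquad\bc=\Rad^*[\om\,\jp u^{-3}\theta_2].
\end{gather*}
The next estimate requires no smallness.

\begin{lemma}\label{Lmult}
One has
\begin{multline*}
|\sN(\theta_1,\theta_2,\sigma)h|_*\lesssim\Big(|\theta_1|_1+|\theta_2|_1+\rho\int\jp u^{-2}\nn{\theta_2}\,du\Big)D^{1/2}\\
+\big(|\theta_1|_2+|\theta_2|_1+\|\sigma\|_*\big)E^{1/2}.
\end{multline*}
Moreover $\int\jp u^{-2}\nn\theta\,du\lesssim|\theta|_0$ for every $\theta$.
\end{lemma}

\begin{proof}
The last assertion holds because $\int\jp u^{-1}\varpi^{-1}du\lesssim1$. The fields $\tilde\bA$ and $\bc$ are of the form $\sT(0,q)$, so Lemma~\ref{LT} gives
\[ \|\tilde\bA\|_*\lesssim|\theta_1|_1,\qquad\|\bc\|_*\lesssim|\theta_2|_1 . \]
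On the unit ball $w\approx w/d\approx\rho^4$, $\bA_0\approx\mathrm{Id}$, and $H^2(\fA)$ is an algebra. The contribution of this ball is thus at most $C(\|\tilde\bA\|_*+\|\bc\|_*)D^{1/2}+C\|\sigma\|_*E^{1/2}$. In the rest of the proof $r\ge1$.

By \eqref{eig}, $|\om|_{A^{-1}}^2\lesssim r\jp u^2$. Also $\nn{\om\cdot\xi}\le|\om|_{A^{-1}}\nn\xi_A$ for $\xi\in\fA^3$. Integration over $\om$ brings a factor $2\pi/r$, and we obtain
\begin{gather}
\nn{(\nabla^i\tilde\bA)\xi}_{A^{-1}}\lesssim\nn\xi_A\sum_{n\le i}\int\jp u^{-2}\nn{\theta_1^{(n)}}\,du\lesssim|\theta_1|_i\,\nn\xi_A,\label{m1}\\
\nn{\bc\cdot\xi}\lesssim r^{-1/2}\,\nn\xi_A\int\jp u^{-2}\nn{\theta_2}\,du.\label{m2}
\end{gather}
Consider the terms $(\nabla^i\tilde\bA)\nabla\nabla^nh$ with $i+n\le2$. By \eqref{m1} they contribute $|\theta_1|_1D^{1/2}$ if $i\le1$. If $i=2$ they contribute $|\theta_1|_2E^{1/2}$, because $\bA_0$ is bounded.

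The derivatives of $\sigma h-\bc\cdot\nabla h$ consist of $\bc\cdot\nabla\nabla^2h$ and of products $\nabla^iT\,\nabla^nh$ with $T\in\{\sigma,\bc\}$, $i,n\le2$ and $i+n\le3$.
\begin{itemize}
\item If $n\le1$, \eqref{sup} gives the bound $\|T\|_*E^{1/2}$.
\item If $n=2$, then $i\le1$, and \eqref{sob} gives $(w/d)\nn{\nabla^iT}^2\lesssim r^{-2}\|T\|_*^2\lesssim w\|T\|_*^2$. The bound is the same.
\item For $\bc\cdot\nabla\nabla^2h$ we use \eqref{m2} and $(rd)^{-1/2}\lesssim\rho$. This gives the remaining term of the statement.\qedhere
\end{itemize}
\end{proof}

\subsection{Existence and uniqueness}\label{Sexist}
Let $\tilde a=a-a_0$. Equation \eqref{eqh} can be written
\begin{equation}\label{split}
\pa_th=\cA h+\sN(\theta_1,\theta_2,\sigma)h+\sigma,
\end{equation}
with
\[ \theta_1=\jp u^4\tilde a,\qquad\theta_2=\jp u^3(u\tilde a+b),\qquad\sigma=v\cdot\bb-\nabla\cdot\bb=\Rad^*[ub-b']. \]
Since $b=(a_0+\tilde a)\,(\log(1+\bar h))'$, we have $\sigma=\sT(p,q)$ with
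\[ p=\jp u^2\big(ua_0\log(1+z_1)-b\big),\qquad
q=\jp u^3\Big(\frac{u\,\tilde a\,z_2}{1+z_1}-(ua_0)'\log(1+z_1)\Big). \]
By \eqref{a0} and \eqref{amina0}, $\theta_1$, $\theta_2$, $p$ and $q$ are admissible functions of $z$ which vanish at $z=0$. The linear parts of $p$ and $q$ are the functions $p_L$ and $q_L$ of \eqref{KT}. So the equation is $\pa_th=L_\mu h+N(h)$, where
\[ N(h)=\sN(\theta_1,\theta_2,\sigma)h+\sT(p-p_L,q-q_L). \]
Lemmas~\ref{LT}, \ref{Lcomp} and~\ref{Lmult} give $|N(h)|_*\lesssim(ED)^{1/2}$ when $\Pi h=0$ and $E$ is small. Hence, on any interval,
\[ \|N(h)\|_\cZ\le C\|h\|_\cY^2 \]
on a small ball of $\{h\in\cY:\Pi h=0\}$.

This holds for complex $h$, and the proof of Lemma~\ref{Lcomp} exhibits $N$ as a uniform limit of continuous polynomial maps. So $N$ is holomorphic, and Cauchy's estimate gives, on a smaller ball,
\[ \|N(h_1)-N(h_2)\|_\cZ\le C\big(\|h_1\|_\cY+\|h_2\|_\cY\big)\|h_1-h_2\|_\cY . \]
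For real $h$ the conservation laws give $\Pi N(h)=0$.

We can now apply Proposition~\ref{Plin} and the contraction principle. There is $c_2>0$, independent of $\mu$ and of $t_0\ge0$, such that every real $h(t_0)\in\cX$ with
\begin{equation}\label{small}
\Pi h(t_0)=0,\qquad E(t_0)\le c_2^2
\end{equation}
gives rise to a strong solution on $[t_0,\infty)$ with
\begin{equation}\label{bound}
\|h\|_{\cY([t_0,\infty))}\le C\,E(t_0)^{1/2}.
\end{equation}
We take $c_2$ so small that this solution lies in the interior of the ball of contraction. We shall decrease $c_2$ finitely many times below.

Suppose that another strong solution agrees with $h$ on $[t_0,t_1]$. Its norm in $\cY([t_0,t])$ is continuous in $t$, so it lies in the same ball for $t$ slightly larger than $t_1$. It therefore agrees with $h$ up to such a time $t$. This proves uniqueness.

For $t_0=0$ we have $E(0)\approx\|\hin\|_\cX^2$, and \eqref{unif} follows from \eqref{sup} and \eqref{bound}. By \eqref{zest}, $z$ is uniformly small. Hence $Y$ can vanish only for small $|u|$, where $X$ is close to $1$, and \eqref{P} holds.

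\subsection{Relaxation}\label{Srelax}
Let $h$ be the solution just constructed. Put $\phi=\log(1+h)$ and
\[ \mathcal H=\int\big((1+h)\log(1+h)-h\big)M\,dv\approx\|h\|_{L^2(M)}^2 . \]
Testing \eqref{BLR} with $\phi$ gives the $H$ theorem in the form
\[ \frac{d\mathcal H}{dt}=-\frac12\iint J\,\Big(\iint_{\om\cdot v=\om\cdot v_*=u}\big(\pa_\om\phi-(\pa_\om\phi)_*\big)^2FF_*\Big)\,d\om\,du . \]
If $F$ and $J$ are replaced by $M$ and $a_0/m$, the right-hand side becomes $-\cD_\mu(\phi)$. We have $F\approx M$, and $J\approx a_0/m$ by \eqref{amina0}. Hence $d\mathcal H/dt\le-c\,\cD_\mu(\phi)$.

Now $\phi-\Pi\phi=h+(\mathrm{Id}-\Pi)(\phi-h)$ and $|\phi-h|\le\|h\|_\infty|h|$. The projection $\Pi$ is bounded on $L^2(\ell\jp v^{-1}M)$, uniformly in $\mu$. For $c_2$ small, Lemma~\ref{LGauss} therefore gives
\[ \frac{d\mathcal H}{dt}\le-c\int h^2\,\ell\,\jp v^{-1}M\,dv . \]
We split the velocities as in \cite{Ca,SG}. The function $\ell(r)/\jp r$ is nonincreasing and $h^2\lesssim E(t_0)$. So, for every $R\ge1$,
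\[ \frac{d\mathcal H}{dt}\le-c\,\frac{\ell(R)}R\Big(\mathcal H-CE(t_0)\,e^{-R^2/4}\Big). \]
It follows that $\mathcal H(t_0+t)\lesssim E(t_0)\,(e^{-ct\ell(R)/R}+e^{-R^2/4})$. For $t\ge1$ we take $R=(t\ell(t))^{1/3}$, for which $\ell(R)\approx\ell(t)$. This proves \eqref{decay} and completes the proof of Theorem~\ref{T1}.

\section{The Landau approximation}\label{S4}

For given $h$, the right-hand side of \eqref{eqh} is linear in $a=G+\mu GJ^\sharp$. It is thus equal to
\begin{equation}\label{LandSplit}
L_0h+\Gamma(h,h)+\mu\,Q^\sharp(h),
\end{equation}
where $Q^\sharp$ is obtained by putting $GJ^\sharp$ in place of $a$, and
\[ \Gamma(h,g)=(\nabla-v)\cdot\int_{\Sph}\om\,m\,\big(\bar h\,\pa_\om g-\bar h'g\big)\,d\om . \]

\subsection{Data close to equilibrium}\label{Sclose}
Let $h^\mu$ and $h^0$ be solutions satisfying \eqref{small}, and let $g=h^\mu-h^0$. Then $\Pi g=0$ and
\[ \pa_tg=L_0g+\Gamma(h^\mu,g)+\Gamma(g,h^0)+\mu\,Q^\sharp(h^\mu). \]
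We test this equation with $gM$. In this subsection $\|\cdot\|$ is the $L^2$ norm for the measure $m(\om\cdot v)M\,d\om\,dv$. Lemma~\ref{LGauss} for $\mu=0$, the bound $\Rad^*m\lesssim\jp v^{-1}$, and Jensen's inequality on each plane give
\[ \|g\|^2+\|\pa_\om g\|^2+\|\bar g\|^2+\|\bar g'\|^2\lesssim\cD_0(g). \]

By \eqref{sup}, \eqref{zest} and \eqref{bound}, the functions $h^0$, $\bar h^\mu$ and $(\bar h^\mu)'$ are $O(c_2)$ uniformly. The Gaussian mean of $|\nabla h^0|^2$ on any plane is $O(c_2^2)$. To see this from \eqref{mean}, use \eqref{sup} for $r\ge1$ and Hardy's inequality on the unit ball. Consequently the two terms containing $\Gamma$ contribute at most
\[ \|\pa_\om g\|\,\Big(\|\bar h^\mu\pa_\om g-(\bar h^\mu)'g\|+\|\bar g\,\pa_\om h^0-\bar g'h^0\|\Big)\le Cc_2\,\cD_0(g). \]

By Lemma~\ref{Lcoef}, $|GJ^\sharp|\lesssim\jp u^{-3}$. Using \eqref{Mouhot}, the inequality $\jp{u\om+\xi}\le\jp u\jp\xi$, and Jensen's inequality again, we find
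\begin{multline*}
\Big|\int Q^\sharp(h^\mu)\,gM\Big|\lesssim\iint\jp u^{-3}\big(|\nabla h^\mu|+|(\bar h^\mu)'|\big)|\nabla g|\,M\,d\om\,dv\\
\lesssim\cD_0(g)^{1/2}\Big(\int\jp v^3|\nabla h^\mu|^2M\Big)^{1/2}\lesssim\cD_0(g)^{1/2}D(h^\mu)^{1/2}.
\end{multline*}
For $c_2$ small we conclude that $\frac d{dt}\|g\|_{L^2(M)}^2\le C\mu^2D(h^\mu)$. By \eqref{bound},
\begin{equation}\label{diff}
\sup_{t\ge t_0}\|g(t)\|_{L^2(M)}\le\|g(t_0)\|_{L^2(M)}+C\mu\,E(h^\mu(t_0))^{1/2}.
\end{equation}
With $t_0=0$ this is Theorem~\ref{T2}.

\subsection{Large data}
We prove Theorem~\ref{T3} by following the Landau solution until it satisfies \eqref{small}. Constants may now depend on $\hin$.

\smallskip\noindent{\bf Step 1}. We collect the properties of the Landau solution $F^0$. The datum is a positive Schwartz function, bounded by a multiple of $M$, with finite Fisher information. We use three known results.
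\begin{itemize}
\item A datum bounded by a Maxwellian gives rise to a global, smooth, positive solution whose Fisher information is nonincreasing \cite{GS}.
\item Bounded solutions with finite energy are unique \cite{Fo}. In particular isotropy is preserved.
\item If all the moments of the datum are finite, each moment of the solution grows at most linearly in time, and the relative entropy with respect to $M$ is $O(t^{-n})$ for every $n$ \cite{CDH}.
\end{itemize}

By the Sobolev inequality, $F^0$ is bounded in $L^1\cap L^3$ uniformly in time. It solves $\pa_tF^0=\bA:\nabla^2F^0+8\pi^2(F^0)^2$. The matrix $\bA$ is bounded and uniformly H\"older continuous in $v$, and the bounds on mass, energy and entropy give $\bA\ge c\jp v^{-3}$. We regard one factor $F^0$ as a potential in $L^\infty_tL^3_v$, which is subcritical. Local parabolic estimates, valid up to $t=0$, then bound the local H\"older norms of $F^0$ and $\nabla F^0$ by a power of $\jp v$. Interpolation with the moments turns this into rapid decay in $v$, at the cost of a power of $\jp t$. This improves the regularity of $\bA$, and the argument can be repeated.

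Thus each Schwartz seminorm of $F^0(t)$ grows at most polynomially. Interpolating with $\|F^0-M\|_{L^1}=O(t^{-n})$, we find that
\begin{equation}\label{Schw}
\text{each Schwartz seminorm of $F^0(t)-M$ is $O(\jp t^{-n})$ for every $n$.}
\end{equation}
If the datum is isotropic, \eqref{iso} shows that $Y$ vanishes only at $u=0$, where $X=2\pi\int_\R F^0(|s|)\,ds>0$. So \eqref{P} holds for all $t$ in that case.

\smallskip\noindent{\bf Step 2}. We show that $h^0=F^0/M-1$ satisfies \eqref{small} at some time. In this step the norms are those for $\mu=0$. Put
\[ a_1=\Rad(F^0-M),\qquad b_1=a_1'+ua_1 . \]
Then $h^0$ solves the linear equation of Lemma~\ref{Lloc} with these coefficients, with $\cB=0$, and with source $\sigma=\Rad^*[ub_1-b_1']$. All the derivatives $\pa^\alpha\Omega^\beta\sigma$ are $O(\jp v^{-1})$, and hence belong to $L^2(\jp v^{-3/2}dv)$. On a bounded time interval $\Rad F^0\ge c$ for $|u|\le1$, which implies $\bA\ge c\bA_0$ by the computation \eqref{eig}.

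The lemma gives a solution $\tilde h$ with datum $\hin$ and with all derivatives in $L^2(\jp v^{-3/2}dv)$. The functions $M(1+\tilde h)$ and $F^0$ are bounded solutions of the same linear parabolic equation with bounded coefficients. By the maximum principle they are equal, so $h^0=\tilde h$. The maximum principle for $1+h^0$ also gives $1+h^0\ge e^{-Ct}\inf(1+\hin)$.

Next, $\pa_th^0=L_0h^0+\Gamma(h^0,h^0)$, where
\[ \Gamma(h^0,h^0)=\sN\big(\jp u^4a_1,\ \jp u^3(ua_1+b_1),\ \sigma\big)h^0,\qquad\sigma=\sT\big(0,\jp u^3(ub_1-b_1')\big). \]
We apply Lemmas~\ref{LT} and~\ref{Lmult}, using \eqref{Schw}, $\jp u^{-3}\varpi\le2\rho^4$ and $E\le\rho^3D$. They give
\[ |\Gamma(h^0,h^0)|_*\le C\jp t^{-1}D(h^0)^{1/2}. \]
If $t_0$ is large, this source can be absorbed in the estimate of Proposition~\ref{Plin} on $[t_0,t_1]$, uniformly in $t_1$. Hence
\[ \int_{t_0}^\infty\rho^{-3}E(h^0)\,dt\le\int_{t_0}^\infty D(h^0)\,dt<\infty . \]
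But $\rho^{-3}=(\rho_0^3+\lambda t)^{-1}$ is not integrable. We may therefore fix a time $T$ such that $E(h^0(T))\le c_2^2/4$.

\smallskip\noindent{\bf Step 3}. We solve \eqref{BL} on $I=[0,T]$ for small $\mu$. Constants may depend on $T$, and the norms are those with parameter $\mu$. Note that $D(h^0)$ is bounded on $I$ uniformly in $\mu$, because $\bA_0$ is bounded.

Write $L_\mu=L_0+\mu(\cA^\sharp+\cK^\sharp)$, where $\cA^\sharp$ and $\cK^\sharp$ are defined with $a^\sharp$ in place of $a_0$. By \eqref{LandSplit}, $h^0+g$ is a solution with datum $\hin$ if and only if $g(0)=0$ and
\begin{equation}\label{eqg}
\pa_tg-L_\mu g-\Gamma(h^0,g)-\Gamma(g,h^0)=\Gamma(g,g)+\mu\,\mathcal R(g),
\end{equation}
where $\mathcal R(g)=Q^\sharp(h^0+g)-\cA^\sharp g-\cK^\sharp g$.

The left-hand side is covered by Lemma~\ref{Lloc}, with $a_1,b_1$ as in Step 2 and $\cB g=\cK g+\Gamma(g,h^0)$. Indeed $a_0+a_1=\Rad F^0+\mu a^\sharp$, where $\Rad F^0\ge cm$, and $a^\sharp\approx|u|^{-3}$ for large $|u|$. So $a_0+a_1\ge ca_0$ for small $\mu$. Furthermore $\Gamma(g,\cdot)=\sN(\theta_1,\theta_2,\sigma)$ with $\theta_1=\jp u^4m\bar g$, $\theta_2=\jp u^3m(u\bar g+\bar g')$, and $\sigma$ equal to the value of $\cK g$ for $\mu=0$. Lemmas~\ref{Lbar} and~\ref{LT} give
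\[ |\theta_1|_2+|\theta_2|_1\lesssim E(g)^{1/2},\qquad\|\sigma\|_*\lesssim D(g)^{1/2}. \]
By Lemma~\ref{Lmult}, $\cB$ satisfies the assumptions of Lemma~\ref{Lloc}, and $\Gamma$ is a bounded bilinear map from $\cY(I)\times\cY(I)$ to $\cZ(I)$.

We claim that $\mathcal R$ is holomorphic and bounded, uniformly in $\mu$, from a small ball of $\{g\in\cY(I):\Pi g=0\}$ to $\cZ(I)$. The decomposition \eqref{split}, with $a^\sharp$ and $GJ^\sharp$ in place of $a_0$ and $a$, gives
\begin{gather*}
\mathcal R(g)=\cA^\sharp h^0-\cK^\sharp g+\sN(\theta_1^\sharp,\theta_2^\sharp,\sigma^\sharp)(h^0+g)+\sigma^\sharp,\\
\sigma^\sharp=\sT(p^\sharp,q^\sharp).
\end{gather*}
Here $\theta_1^\sharp,\theta_2^\sharp,p^\sharp,q^\sharp$ are functions of $u$ and of $z[h^0]+z[g]$. The first term is bounded because $h^0$ is smooth and $\cA^\sharp$ has bounded coefficients. The second is bounded as in \eqref{KT}.

For the other two terms, we check that the four functions are admissible in the variable $z[g]$. The proof of \eqref{zest}, applied to higher derivatives, shows that all derivatives of $z[h^0]$ are bounded. It also shows that $t\mapsto z[h^0]$ is continuous for $\|\cdot\|_{(1)}$, so $z[h^0]\to0$ as $|u|\to\infty$, uniformly on $I$. For large $|u|$, admissibility thus follows from Lemma~\ref{Lcoef}. The remaining values of $(t,\om,u)$ form a compact set. On it $1+\bar h^0\ge c$, and \eqref{P} gives $(\tau+X)^2+Y^2\ge c(1+\tau)^2$ for $\tau\ge0$. So the last paragraph of the proof of Lemma~\ref{Lcoef} applies.

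The values of the four functions at $z[g]=0$ have bounded norm $|\cdot|_2$, since $\jp u^{-3}\varpi$ is integrable. We subtract these values and use Lemma~\ref{Lcomp}. Each of the four functions then satisfies $|\cdot|_1\lesssim1$ and $|\cdot|_2\lesssim1+D(g)^{1/2}$. The claim follows from Lemmas~\ref{LT} and~\ref{Lmult}.

By Cauchy's estimate, $\mathcal R$ is Lipschitz on a smaller ball. The conservation laws, polarized in the case of $\Gamma$, show that the condition $\Pi g=0$ is preserved when \eqref{eqg} is solved by iteration. For small $\mu$, the contraction principle gives a solution with
\[ \|g\|_{\cY(I)}\le C\mu . \]
It is unique by the continuity argument of Subsection~\ref{Sexist}.

\smallskip\noindent{\bf Step 4}. For small $\mu$, the solution $h^\mu=h^0+g$ satisfies the bounds of Theorem~\ref{T3} on $[0,T]$, and it satisfies \eqref{small} at $t_0=T$. By Subsections~\ref{Sexist} and~\ref{Srelax} it extends uniquely to $[T,\infty)$, where $|h^\mu|\le1/2$ and the stated decay holds. Finally, \eqref{diff} with $t_0=T$ gives $\|h^\mu(t)-h^0(t)\|_{L^2(M)}\le C\mu$ for $t\ge T$. This completes the proof of Theorem~\ref{T3}.

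\end{document}
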